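# How far anomalous transport can delay dynamical localization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the localization length of the quantum kicked rotor, defined by the typical decay of its Green function, is at most $\exp[(K/\hbar)^A]$ with an absolute constant $A$. The same bound limits the duration of ballistic transport. It holds for all $K/\hbar\ge2$, with no arithmetic or semiclassical condition on $\hbar$. In the first accelerator-mode window both quantities typically exceed $\exp(\hbar^{-1/6})$, so the bound is optimal up to the value of $A$.

Quantum interference is expected to stop chaotic diffusion in the kicked rotor [1], at a localization length $\xi$ of order $(K/\hbar)^2$ [2]. Sundaram and Zaslavsky [3] found numerically that $\xi$ is strongly enhanced where the standard map has accelerator modes. They argued that localization requires classical flights to be cut off, and estimated the cutoff from a self-similar island hierarchy. They left open the regime of islands smaller than $\hbar$. Tunneling models and numerics [4–6] indicate that the enhancement can be exponential in $1/\hbar$. These works do not show how large it can be at worst.

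Rigorous results cover other ground. Bourgain [7] proved localization for weak kicks. Shi and Wen [8] recently proved it at all couplings for the nearest-neighbor version of the tangent model of Ref. [1]; see also Ref. [9] for skew-shift Schrödinger operators. A strong kick couples about $K/\hbar$ channels, and the difficulty is to control the slowest-decaying one. We know of no published upper bound on $\xi$ in this case.

In this letter we give such a bound and show that accelerator modes force its form. Put $k=K/\hbar$ and $n=-i\partial_q$, with eigenvectors $e_n$. On the momenta $p=\hbar n+\beta$, one period of the evolution is
$$U_\beta=e^{-i(\hbar n^2/2+\beta n)}e^{-ik\cos q}.$$
Let $G=(1-e^{i\omega}U_\beta)^{-1}$, with matrix elements taken at $\omega+i0$. Let $\mathbb E$ be the uniform average over $\omega$ and $\beta$ modulo $2\pi$. With $\Pi_N$ the projection on $|n-N|\le k$, put $\mathcal T_N=\|\Pi_NG\Pi_0\|$. We define $\xi$ as the infimum of the lengths $\ell$ for which
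$$\mathbb E\ln\mathcal T_N\le-N/\ell\quad\text{for all }N\ge\ell .$$
The spread of a plane wave is $\langle n^2\rangle_t=\mathbb E\|nU_\beta^te_0\|^2$. The flight time $t_*$ is the last time at which $\langle n^2\rangle_t>t^2$.

*(I) There are absolute constants $A,C,c>0$ such that, for every $\hbar$ and every $k\ge2$,*
$$\xi,\ t_*\le\exp(k^A),\qquad \langle n^2\rangle_t\le \frac{Ck^5t^2}{(\ln t)^{c}}\quad(t\ge2).\tag{1}$$
*If $\hbar/2\pi$ is irrational, then also $\limsup_{|n|\to\infty}|n|^{-1}\ln|G_{n0}|\le-\exp(-k^A)$ for almost every $(\omega,\beta)$.*

*(II) For almost every $K$ with $2\pi<K<\sqrt{4\pi^2+16}$, and all sufficiently small $\hbar$,*
$$\xi,\ t_*\ge\exp(\hbar^{-1/6}).\tag{2}$$

This is the window studied in Ref. [3]. Statement (II) is a rigorous, weaker form of the predictions of Refs. [4–6]. The main result is (I). Its proof makes $\beta$ complex, in the spirit of Herman's subharmonicity method [10], which puts gain on one side of a cut and loss on the other. The Wronskian at the cut must be nearly constant over some range of scales. Comparing two cuts then shows that almost no flux passes at that scale.

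Below, $\kappa=k/2$, the letter $C$ denotes absolute constants, and $\|\cdot\|_1$, $\|\cdot\|_2$ are the trace and Hilbert–Schmidt norms. Let $D$ be diagonal with entries
$$d_n=e^{i[\zeta+(2n+1)\tau-\hbar n^2/2]},\qquad\zeta=x+i\eta,\quad\tau=y+i\epsilon .$$
For $\eta=\epsilon=0$ we have $De^{-ik\cos q}=e^{i\omega}U_\beta$ with $\omega=x+y$ and $\beta=-2y$. Thus $\mathbb E$ is the uniform average over $x,y$. Translation by $j$ sites acts as
$$(\zeta,\tau)\mapsto\big(\zeta+2j\tau-\hbar j(j-1)/2,\ \tau-\hbar j/2\big).\tag{3}$$
It preserves the law of $(x,y)$ and raises $\eta$ by $2j\epsilon$. For $\epsilon=0$, reflections also preserve the law of $D$.

We spread the kick over a time $0\le s\le1$, as in the quasienergy formalism [11]. For an interval $\Lambda\subset\mathbb Z$, let $\cos_\Lambda$ be the matrix of $\cos q$ restricted to $\Lambda$. Let $\phi=\mathcal G_\Lambda f$ solve
$$(-i\partial_s+k\cos_\Lambda)\phi=f,\qquad\phi_n(0)=d_n\phi_n(1).\tag{4}$$
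This is a nearest-neighbor chain with hopping $\kappa$ and a copy of $L^2(0,1)$ at each site. A tilde will denote conjugation, $\tilde{\mathcal G}_\Lambda=e^{i\zeta s}\mathcal G_\Lambda e^{-i\zeta s}=(H_\Lambda-\zeta)^{-1}$. Here $H_\Lambda$ is the operator (4) at $\zeta=0$, which is self-adjoint if $\epsilon=0$.

Put $W(s)=e^{-isk\cos_\Lambda}$, $(J\psi)(s)=W(s)\psi$, $T_+=DW(1)$ and $T_-=W(-1)D^{-1}$. Variation of constants gives
$$\mathcal G_\Lambda=S\pm\tfrac i2JFJ^*,\qquad F=2R-1,\quad R=(1-T_\pm)^{-1}.\tag{5}$$
The operator $S$ is self-adjoint, with kernel $\frac i2\operatorname{sgn}(s-s')W(s-s')$. We use the lower sign on left half-lines and the upper sign otherwise.

If $\|T\|<1$, then $\operatorname{Re}F=R^*(1-T^*T)R\ge0$. Kolmogorov's inequality [12] states that if $f$ is holomorphic in the disc, $\operatorname{Re}f>0$ and $f(0)=1$, then $|f|^{1/2}$ has circular means at most $\sqrt2$. By polarization, $\mathbb E|F_{nm}|^{1/2}\le C$.

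The weights $V_j=\operatorname{diag}(e^{-|n-j|/k})$ satisfy
$$\|V_j^{-1}W(s)V_j\|\le e^{|s|k\sinh(1/k)}\le e^{1.1|s|}.\tag{6}$$
Hence the map $V_j\psi\mapsto(J\psi)_j$ has Hilbert–Schmidt norm at most $C$, and
$$\|(JFJ^*)(j,l)\|_1\le C\|V_jFV_l\|_2,\qquad\mathbb E\|V_jFV_l\|_2^{1/2}\le Ck^2.\tag{7}$$
The first inequality holds for any bounded operator in place of $F$, and the second whenever $\|T\|<1$. Also $\|S(j,l)\|_2\le1$.

The Weyl operators and the Wronskian at the cut $j$ are
$$M_j^+=\mathcal G_{[j,\infty)}(j,j),\quad M_j^-=\mathcal G_{(-\infty,j-1]}(j-1,j-1),\quad h_j=\det(1-\kappa^2M_j^+M_j^-).$$
We omit the index when $j=0$. The quantity $u=\operatorname{Tr}\operatorname{Im}M^+$ measures the flux that a half-line can carry away. The central estimate is
$$\mathbb E\min(1,u)\le Ck\,[\ln(1/\eta)]^{-1/701}\qquad(\epsilon=0,\ 0<\eta<1).\tag{8}$$
To prove it, take any $X\ge k$ that exceeds a large absolute constant. Call an event *likely* if it fails with probability $O(1/X)$. We shall intersect only a bounded number of likely events. There are four steps.

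First, the Wronskian is not too small. Let $\eta=0$ and $\epsilon>0$. Then $M^\pm$ are holomorphic in $w=e^{i\tau}$ on the unit disc, and $\pm\operatorname{Im}M^\pm\ge0$. Their $S$ parts agree by mirror symmetry, so $M^+-M^-$ is trace class. The operators $a=(1+i\kappa M^-)^{-1}$ and $b=(1-i\kappa M^+)^{-1}$ lie within norm distance $\frac12$ of $\frac12$. Since $b(1-\kappa^2M^+M^-)a=a+b-1$ is therefore a contraction, the holomorphic function
$$\hat h=h\det(ab)$$
satisfies $|\hat h|\le1$.

At $w=0$ the boundary conditions are $\phi(0)=0$ on the right and $\phi(1)=0$ on the left. There $M^-=M^{+*}$, and $Z=\kappa^2M^+M^-\ge0$ has trace at most $\kappa^2$. Given $f$, solve the left problem with source $-\kappa f$ at site $-1$. Then solve the right problem with source $-\kappa\phi_{-1}$ at site $0$. We get $\phi_0=Zf$, and $\phi$ solves the differential equation on all of $\mathbb Z$ with source $-\kappa(1-Z)f$ at site $-1$.

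Let $P$ project on $n\ge0$, and put $P'=1-P$. The factorization $W(1)=e^{-i\kappa e^{iq}}e^{-i\kappa e^{-iq}}$ writes $P'W(1)P'$ as a product of two triangular operators, each with inverse of norm at most $e^\kappa$. Since $P\phi(0)=P'\phi(1)=0$, Duhamel's formula gives $\|\phi(0)\|\le\kappa e^k\|(1-Z)f\|$, and then
$$\|Zf\|\le\kappa(1+e^k)\|(1-Z)f\|.$$
Each eigenvalue $\lambda$ of $Z$ thus obeys $\ln|1-\lambda|\ge-Ck\lambda$. So $\ln|h|\ge-Ck^3$ at $w=0$. There we also have $\|(ab)^{-1}-1\|_1\le Ck^2$. Jensen's inequality now yields
$$\mathbb E\ln(1/|\hat h|)\le Ck^3\quad\text{for every }\epsilon>0.\tag{9}$$

Second, there is a range of $\epsilon$ over which $h$ and $M^\pm$ hardly change. For a holomorphic Hilbert-space-valued $f(w)$ and $0<\nu\le1$, one has $\Delta\|f\|^\nu\ge\nu^2\|f\|^{\nu-2}\|f'\|^2$. Green's formula gives the Hardy–Stein inequality [13],
$$\int_0^\infty\mathbb E\big[\|f\|^{\nu-2}\|\partial_\tau f\|^2\big]\,\epsilon\,d\epsilon\le\nu^{-2}\sup_\epsilon\mathbb E\|f\|^\nu .$$
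Apply it to $f=\hat h$ with $\nu=X^{-4}$. Apply it also to $f=(1,V_0F_+V_0,V_{-1}F_-V_{-1})$ with $\nu=\frac12$, where $F_\pm$ belong to the two half-lines. In each case put
$$v_j=\int_{X^{-400(j+1)}}^{X^{-400j}}\|f\|^{\nu/2-1}\|\partial_\tau f\|\,d\epsilon .$$
Cauchy–Schwarz gives $\sum_j\mathbb Ev_j^2\le X^9$. So for some $1\le j\le X^{700}$ it is likely that both $v_j$ are at most $X^{-340}$.

Along this segment $\|f\|^{\nu/2}$ changes by at most $v_j$. By (9) and (7), it is therefore likely that $|\hat h|^{\nu/2}\ge\frac12$ throughout, and that the second function has norm at most $CX^6$ throughout. Hence $\ln\hat h$ varies by $O(X^{-340})$, and $M^\pm$ vary by $O(X^{-335})$ in trace norm. Moreover $|\partial_\tau\ln\det(ab)|\le\kappa\sum_\pm\|\partial_\tau M^\pm\|_1$. Put
$$\epsilon_0=X^{-400j},\qquad\epsilon_1=X^{-400}\epsilon_0\ge\exp(-X^{701}).$$
We have shown that, likely,
$$|h(\epsilon_1)/h(\epsilon_0)-1|\le X^{-300},\qquad\|M^\pm(\epsilon_1)-M^\pm(\epsilon_0)\|_2\le X^{-300}.\tag{10}$$

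Third, these functions continue in $\zeta$ to a distance nearly $\sqrt\epsilon$. Let $\epsilon$ be $\epsilon_0$ or $\epsilon_1$, and let $T$ belong to either half-line at $\zeta=x$. Put $\sigma=\sqrt\epsilon/X$ and $R'=[1-(1-4\sigma)T]^{-1}$. For any fixed Hilbert–Schmidt operator $B$, Parseval's identity in $x$ gives
$$\mathbb E\|R'B^*\|_2^2,\ \ \mathbb E\|BR'\|_2^2\le\|B\|_2^2/(4\sigma).\tag{11}$$

Suppose $\|R\|>1/\sigma$, and take a unit vector $\psi$ with $\|(1-T)\psi\|<\sigma$. For $T_+$ we use adjoints here, so that the diagonal factor acts first. Let $\chi$ project on the sites of the half-line with $|2n+1|\le\epsilon^{-1/2}$. Since $\|T\psi\|>1-\sigma$, we have $\|(1-\chi)\psi\|^2\le2/X$. Also $4\sigma\|R'\|\le1$ and $4\sigma\|R'\psi\|\ge\frac34$, so $4\sigma\|R'\chi\|_2\ge\frac12$. By (11) this has probability at most $16/X$.

Thus $\|R\|\le1/\sigma$ is likely. On that event the Neumann series continues $R(\zeta)$ to $|\zeta-x|\le\sigma/4$. There it equals $R'$ times a commuting factor of norm at most $C$. Since $\partial_\zeta F=\pm2iRTR$, Eqs. (11) and (7) show that for fixed $B$ and $l$ it is likely that, on this disc,
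$$\|B\,\partial_\zeta F\,B^*\|_1\le CX\|B\|_2^2/\sigma,\qquad\|V_lFV_l\|_2\le CX^6.\tag{12}$$
The second bound follows by integrating the first with $B=V_l$.

Consequently $\ln|h|\le CX^{14}$ on the disc. At its center, $\ln|h|\ge\ln|\hat h|\ge-X^4$ is likely. By Jensen's formula, $h$ then has at most $CX^{14}$ zeros within $\sigma/8$ of $x$. For fixed $y$, divide the $x$ circle into arcs of length about $\sigma/16$, and apply this count in each arc that meets the event. This shows that, likely, no zero lies within $\sigma X^{-15}$ of $x$. The Borel–Carathéodory inequality now gives, likely,
$$\|\mathbf f(\zeta)\|\le X^{15}\quad\text{for }|\zeta-x|\le r_\epsilon=X^{-17}\sqrt\epsilon,\tag{13}$$
where $\mathbf f=(\ln[h(\zeta)/h(x)],M^+,M^-)$ is holomorphic and operators carry the norm $\|\cdot\|_2$.

Fourth, we compare two cuts. Take $\epsilon=\epsilon_1$ and
$$\delta=X^{-100}r_{\epsilon_1}=X^{-300}r_{\epsilon_0},\qquad L=\lfloor\delta/2\epsilon_1\rfloor\ge X^{280}.$$
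Use (10) at $x$ and $x\pm\delta$, and (13) at the level $\epsilon_0$. This gives $\|\mathbf f(x\pm\delta)-\mathbf f(x)\|\le CX^{-285}$ at the level $\epsilon_1$. No multiple of $2\pi i$ can appear in the logarithm, because (13) at $\epsilon_1$ already makes this difference small.

The Taylor remainder of $\mathbf f$ after the quadratic term is $O(X^{-285})$ for $|\zeta-x|\le2\delta$. The two differences then bound the linear and quadratic terms by the same amount. Since $\delta L\ge X^{-234}/4$, it is likely that
$$\|\partial_\zeta\mathbf f\|\le CX^{-285}/\delta\le CX^{-51}L\quad\text{for }|\zeta-x|\le\delta.\tag{14}$$
This passage from one variable to the other resembles the Lindelöf–Čirka principle [14]. Because $2L\epsilon_1\le\delta$, Eq. (3) shows that (12) and (14) also apply to the cut $L$ at $\zeta=x$.

Let $I=[0,L-1]$. Let $\Sigma_+$ be $\kappa^2\tilde M_L^+$ acting at site $L-1$, and let $\Sigma_-$ be $\kappa^2\tilde M_0^-$ acting at site $0$. The compressions to $I$ of $\tilde{\mathcal G}_{[0,\infty)}$ and $\tilde{\mathcal G}_{(-\infty,L-1]}$ are the Hilbert–Schmidt operators $\Gamma_\pm=(H_I-\zeta-\Sigma_\pm)^{-1}$. We have $h_0=\det(1-\Gamma_+\Sigma_-)$ and $h_L=\det(1-\Gamma_-\Sigma_+)$. The identity $\Gamma_+-\Gamma_-=\Gamma_+(\Sigma_+-\Sigma_-)\Gamma_-$ gives $h_0/h_L=\det[1+\Gamma_+(\Sigma_+-\Sigma_-)]$. Differentiating,
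$$\partial_\zeta\ln\frac{h_0}{h_L}=\operatorname{Tr}(\Gamma_+-\Gamma_-)+\operatorname{Tr}\Gamma_+\partial_\zeta\Sigma_+-\operatorname{Tr}\Gamma_-\partial_\zeta\Sigma_- .\tag{15}$$

Evaluate this at $\zeta=x$. The left side is bounded by (14). Each of the last two terms involves one diagonal block of $\Gamma_\pm$, whose norm $\|\cdot\|_2$ is likely $O(X^6)$ by (7) and (12). Also $\|\partial_\zeta\tilde M\|_2\le\|\partial_\zeta M\|_2+2\|M\|_2$. Hence $\operatorname{Tr}(\Gamma_+-\Gamma_-)=O(X^{-43}L)$ is likely.

On the other hand, (5) gives
$$\operatorname{Im}\operatorname{Tr}(\Gamma_+-\Gamma_-)=\sum_{n\in I}\rho_n+\tfrac12\operatorname{Re}\operatorname{Tr}BFB^*,\qquad\rho_n=\operatorname{Tr}\operatorname{Im}\mathcal G_{[0,\infty)}(n,n)\ge0.$$
Here $F$ belongs to $(-\infty,L-1]$, and $B$ is the corresponding $J$ followed by restriction to $I$, so that $\|B\|_2^2=L$. The last term is nonnegative at $\zeta=x-2iL\epsilon_1$. By (12) it is at least $-CX^{-115}L$ at $\zeta=x$. So $\sum\rho_n\le CX^{-43}L$ is likely. Averaging over $n$ and using Markov's inequality, we find a fixed $n\in[1,L-1]$ for which $\rho_{n-1}+\rho_n\le X^{-42}$ is likely.

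Put $Y\phi=\phi_n+\kappa M_n^+\phi_{n-1}$. Restricting (4) to $[n,\infty)$ shows that $M_n^+=Y\mathcal G_{[0,\infty)}Y^*$. By (7), it is therefore likely that
$$\operatorname{Tr}\operatorname{Im}M_n^+\le\|Y\|^2(\rho_{n-1}+\rho_n)\le CX^{-28}.$$
By (3), this means that $\mathbb E\min(1,u)\le C/X$ at $(\eta,\epsilon)=(2n\epsilon_1,\epsilon_1)$. Now $u$ is harmonic in each of $e^{i\zeta}$ and $e^{i\tau}$, so $\min(1,u)$ is superharmonic in each. Its mean cannot increase when $\eta$ or $\epsilon$ is lowered. The bound thus holds at $\epsilon=0$ for all $\eta\le\exp(-X^{701})$. Taking $X=[\ln(1/\eta)]^{1/701}$ proves (8); if this $X$ is too small to be allowed, (8) is trivial.

We now derive the bound on $\xi$. From here on $\epsilon=0$. Fix $\eta=\exp(-k^{A_0})$ with $A_0$ a large absolute constant, and put $m_n=\|\operatorname{Im}\tilde M_n^+\|$. Since $m_0\le u+C\eta\|M^+\|$, Eqs. (7) and (8) give $\kappa^2m_n\le1/16$ with probability at least $\frac12$. As in Kotani–Simon theory [15], we use
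$$\operatorname{Im}\tilde M_n^+=\tilde M_n^{+*}(\eta+\kappa^2\operatorname{Im}\tilde M_{n+1}^+)\tilde M_n^+,\qquad\tilde{\mathcal G}_{[1,\infty)}(\ell,1)=(-\kappa)^{\ell-1}\tilde M_\ell^+\cdots\tilde M_1^+ .$$
Iterating the first identity gives
$$\|\tilde{\mathcal G}_{[1,\infty)}(\ell,1)\|^2\le\eta^{-2}\prod_{n=2}^\ell\Big(1+\frac{\eta}{\kappa^2m_n}\Big)^{-1}.$$
Removing the bond $(\ell,\ell+1)$ multiplies the norm of this block by at most $1+\kappa^2/\eta^2$. So $g=\tilde{\mathcal G}_{[1,\ell]}(\ell,1)$ satisfies
$$\mathbb E\ln\|g(x+i\eta)\|\le C\ln(1/\eta)-2\ell\eta .$$
Taking adjoints and reflecting gives the same bound at $x-i\eta$.

The function $\det(1-T_+)\,g$ is entire in $\zeta$, so the mean of the logarithm of its norm is convex in $\operatorname{Im}\zeta$. The determinant contributes exactly $\ell\max(0,-\operatorname{Im}\zeta)$ to this mean. Hence, on the real axis,
$$\mathbb E\ln\|g(x)\|\le C\ln(1/\eta)-\ell\eta .\tag{16}$$

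To return to $G$, take $\operatorname{Im}\zeta>0$ and $\phi=JRe_m$ on $\mathbb Z$. Then
$$|G_{nm}|=|\phi_n(0)|\le\|\phi_n\|+\kappa\|\phi_{n-1}\|+\kappa\|\phi_{n+1}\|.$$
For $m<j\le l<n$, the resolvent identity gives
$$\phi_n=\kappa^2\,\mathcal G_{[j,\infty)}(n,l+1)\,\mathcal G_{[j,l]}(l,j)\,\phi_{j-1}.$$
Choose $j=\lfloor k\rfloor+1$ and $l=N-\lfloor k\rfloor-2$. By (7), $\mathcal T_N$ is at most $\|\mathcal G_{[j,l]}(l,j)\|$ times a factor that is at least $1$ and has mean logarithm at most $C\ln k$. Fatou's lemma preserves this as $\operatorname{Im}\zeta\to0$. With (16) we get $\mathbb E\ln\mathcal T_N\le C\ln(1/\eta)-N\eta$, and so $\xi\le\eta^{-2}$.

For the pointwise statement, note that (7) puts the $M_n^+$ in a Hilbert-space-valued Hardy class $H^{1/2}$. They therefore have boundary values almost everywhere. The products $(\kappa M_\ell^+)\cdots(\kappa M_1^+)$ obey a bound of the form (16), by the same resolvent identity. They form a cocycle over the skew shift (3), which is ergodic for irrational $\hbar/2\pi$. Kingman's subadditive ergodic theorem then gives $\limsup n^{-1}\ln\|\phi_n\|\le-\eta$ almost surely. Reflection handles negative $n$.

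The bound on the energy also follows from (8). Let $0<\eta<1$ be arbitrary, and take $\psi=RP'v$ and $\phi=J\psi$ on $\mathbb Z$. Then $\phi_0=-\kappa M^+\phi_{-1}$, and
$$2\eta\|P\psi\|^2\le\|P\phi(1)\|^2-\|P\phi(0)\|^2=2\kappa\operatorname{Im}\langle\phi_0,\phi_{-1}\rangle\le Ck^2\min(1,u)\|V_0\psi\|^2 .$$
So the operator $\mathcal A=\eta^2P'R^*PRP'$ satisfies
$$\|\mathcal A\|\le C,\qquad\mathcal A\le Ck^2\min(1,u)\,\eta P'R^*V_0^2RP'.$$
Parseval's identity gives $\mathbb E\,\eta\|R^*e_n\|^2\le C$.

Let $\mu$ be the right side of (8). We may assume $\mu<\frac12$, since always $\langle n^2\rangle_t\le k^2t^2$. The event $u\le\sqrt\mu$ contributes at most $Ck^3\sqrt\mu$ to $\mathbb E\operatorname{Tr}\mathcal A$. Its complement has probability at most $\sqrt\mu$. On the complement, split $V_0^2$ at $|n|=k\ln(1/\mu)$. By the min–max principle, $\operatorname{Tr}\mathcal A$ is at most $Ck\ln(1/\mu)$ plus a tail of mean at most $Ck^3\mu^2$. Therefore
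$$\tfrac12\eta^2\sum_te^{-2\eta t}\langle|n|\rangle_t=\mathbb E\operatorname{Tr}\mathcal A\le Ck^3\mu^{1/4},$$
where the equality uses Parseval's identity, translations and reflection.

Some $t_0\in[1/\eta,2/\eta]$ thus has $\langle|n|\rangle_{t_0}\le Ck^3\mu^{1/4}t_0$. By (6), sites beyond $3kt_0$ contribute at most $Ck^2$ to the second moment. Hence $\langle n^2\rangle_{t_0}\le Ck^4\mu^{1/4}t_0^2+Ck^2$.

To pass to all times, consider the displacement
$$\Delta_t=U_\beta^{-t}nU_\beta^t-n=\sum_{j<t}U_\beta^{-j}(k\sin q)U_\beta^j .$$
It satisfies $\langle n^2\rangle_t=\mathbb E\|\Delta_te_0\|^2$. Any translation-covariant family $O$ has $\mathbb E\|Oe_0\|^2=\mathbb E\|O^*e_0\|^2$, so this mean is unchanged when $O$ is conjugated by $U_\beta$. It follows that $\langle n^2\rangle_t^{1/2}$ is subadditive in $t$. Choosing $\eta=t^{-1/2}$ gives $\langle n^2\rangle_t\le Ck^4\mu^{1/4}t^2+Ck^2t$. This is the last bound in (1). It implies the bound on $t_*$, and completes the proof of (I).

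We turn to (II), where constants may depend on $K$. The accelerator mode sits at $q_0$, with $K\sin q_0=2\pi$ and $\Omega=-K\cos q_0\in(0,4)$. Its rotation angle $\alpha$ satisfies $2\cos\alpha=2-\Omega$. For almost every $K$ we have $|e^{im\alpha}-1|\ge cm^{-6/5}$ for all $m\ge1$.

Let $\mathcal V(q)=K(\cos q-\cos q_0)+2\pi(q-q_0)$. On $L^2(\mathbb R)$, with $q=q_0+\sqrt\hbar\,Q$, the evolution in the accelerating frame is
$$U'=e^{-ip^2/2\hbar}e^{-i\mathcal V/\hbar}=U_{\rm lin}e^{-iv(Q)},\qquad v(Q)=\mathcal V/\hbar-\Omega Q^2/2 .$$
Up to a phase, $U_{\rm lin}$ has eigenvalues $e^{-im\alpha}$ in an oscillator basis $|m\rangle$ in which $Q$ is tridiagonal.

Truncate this basis at $m_*=\lfloor\hbar^{-2/11}\rfloor$, and call the truncated position $Q_*$. In the weighted norm $\|2^m\psi\|$, the operator $Q_*$ has norm $O(m_*^{1/2})$. So $v(Q_*)$ has norm $O(\hbar^{1/2}m_*^{3/2})=o(m_*^{-6/5})$, which is small compared with the gap around the $m=0$ eigenvalue. The Riesz projection gives a normalized eigenvector $\psi=|0\rangle+o(1)$ of the unitary matrix $U_{\rm lin}e^{-iv(Q_*)}$, with error measured in the weighted norm. Call its eigenvalue $\lambda$.

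On vectors of bounded weighted norm, $Q-Q_*$ and $Q^2-Q_*^2$ are $O(m_*2^{-m_*})$ in the ordinary norm. By Duhamel's formula, so is $e^{\pm i\sqrt\hbar Q}-e^{\pm i\sqrt\hbar Q_*}$. The function $v$ is a combination of $1$, $Q$, $Q^2$ and these exponentials, with coefficients $O(1/\hbar)$. A second use of Duhamel's formula gives $\|(U'-\lambda)\psi\|\le C\hbar^{-1}m_*2^{-m_*}$. Since $U'^{-1}qU'=q+p-\mathcal V'(q)$, we also have $\|q^2(U'-\lambda)\psi\|\le C$. By Cauchy–Schwarz,
$$\|(1+|q|)(U'-\lambda)\psi\|\le\gamma:=e^{-m_*/4}.$$

Define $\mathcal P_\beta f=\sum_je^{-i\beta(q+2\pi j)/\hbar}f(q+2\pi j)$. It satisfies $\|\mathcal P_\beta f\|\le C\|(1+|q|)f\|$ and $(\hbar n+\beta)\mathcal P_\beta=\mathcal P_\beta\,p$. Up to a phase, $U_\beta\mathcal P_\beta=\mathcal P_{\beta-2\pi}U'$. For $|\beta|\le\pi$, the packets $\psi_l=\mathcal P_{\beta-2\pi l}\psi$ therefore obey
$$U_\beta\psi_l=\lambda_l\psi_{l+1}+O(\gamma),\qquad|\lambda_l|=1.\tag{17}$$
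Because $\psi$ concentrates at $q_0$, we have $\|\psi_l\|=1+o(1)$ and $\|(K\sin q-2\pi)\psi_l\|=o(1)$, uniformly in $l$ and $\beta$. The estimate $\|(1+|q|)p^{m_*}\psi\|\le C(C\hbar m_*)^{m_*/2}$ shows that, up to $O(\gamma)$, the packet $\psi_l$ lives on the sites $|\hbar n+\beta-2\pi l|<\pi$.

Take $N=\lceil\exp(\hbar^{-1/6})\rceil$, so that $\gamma N^2\to0$. Choose $l$ with $|\hbar N+\beta-2\pi l|\le\pi$. Since $k>2\pi/\hbar$, expanding $G$ in powers of $U_\beta$ gives
$$|\langle\Pi_N\psi_l,\,G(\omega+i/N)\,\Pi_0\psi_0\rangle|=e^{-l/N}\|\psi_l\|^2+O(\gamma N^2)=1+o(1).$$
This matrix element belongs to $H^{1/2}$, so its mean logarithm on the boundary is no smaller than in the interior. Hence $\mathbb E\ln\mathcal T_N\ge-o(1)$, which forces $\xi\ge N$.

Equation (17) also gives $\Delta_t\psi_0=(2\pi t/\hbar)(\psi_0+o(1))$ for $1\le t\le N$. Thus
$$3k\langle n^2\rangle_t\ge\mathbb E\|\Delta_t\Pi_0\|_2^2\ge(\pi t/\hbar)^2 .$$
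For small $\hbar$ this gives $\langle n^2\rangle_t>t^2$, so $t_*\ge N$. This proves (2).

In conclusion, every ballistic flight of the kicked rotor is cut off, in the averaged sense of (1), by the time $\exp[(K/\hbar)^A]$, whether or not $\hbar$ resolves the islands. For almost every $K$ in the accelerator window, both $\ln\ln\xi$ and $\ln\ln t_*$ are of exact order $\ln(1/\hbar)$. This is compatible with the power-law break time of Ref. [3], which concerns orbits that stick to an island from outside.

Two limitations remain. Our value of $A$ is in the thousands, while tunneling arguments [4,5] suggest that the true exponent is $1$. Also, the results concern the Green function and the energy averaged over $\beta$; they do not by themselves establish pure point spectrum.

[1] S. Fishman, D. R. Grempel and R. E. Prange, Phys. Rev. Lett. **49**, 509 (1982).

[2] D. L. Shepelyansky, Phys. Rev. Lett. **56**, 677 (1986).

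[3] B. Sundaram and G. M. Zaslavsky, *Anomalous transport and quantum-classical correspondence*, arXiv:chao-dyn/9901022.

[4] J. D. Hanson, E. Ott and T. M. Antonsen, Phys. Rev. A **29**, 819 (1984).

[5] A. Iomin, S. Fishman and G. M. Zaslavsky, Phys. Rev. E **65**, 036215 (2002).

[6] L. Hufnagel, R. Ketzmerick, M.-F. Otto and H. Schanz, Phys. Rev. Lett. **89**, 154101 (2002).

[7] J. Bourgain, Ann. of Math. **156**, 249 (2002).

[8] Y. Shi and L. Wen, *All coupling Anderson localization in the quantum kicked rotor model*, arXiv:2611.18320.

[9] *All coupling localization for quadratic skew-shift Schrödinger operators*, arXiv:2612.36474.

[10] M. R. Herman, Comment. Math. Helv. **58**, 453 (1983).

[11] J. S. Howland, Math. Ann. **207**, 315 (1974).

[12] P. L. Duren, *Theory of $H^p$ Spaces* (Academic Press, 1970).

[13] P. Stein, J. London Math. Soc. **8**, 242 (1933).

[14] W. Rudin, *Function Theory in the Unit Ball of $\mathbb C^n$* (Springer, 1980), Sec. 8.4.

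[15] S. Kotani and B. Simon, Commun. Math. Phys. **119**, 403 (1988).
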